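\documentclass[oneside]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\fpr}{fpr}
\DeclareMathOperator{\orb}{orb}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\divi}{div}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title{The Guralnick--Thompson property for polarized varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We call a finite simple group exotic if it is neither cyclic nor alternating. Let $X$ be a smooth complex projective variety with an ample divisor $L$, and consider the finite morphisms from $X$ defined by multiples of $L$. We show that only finitely many exotic groups are monodromy groups of such morphisms. If $\pi_1(X)$ is finite, then only finitely many are composition factors of these monodromy groups. This extends the Guralnick--Thompson conjecture, a theorem for curves, to every dimension and every Kodaira dimension. For endomorphisms we obtain bounds depending only on the dimension.
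\end{abstract}

\maketitle

\section{Introduction}

\begin{defn}
A \emph{cover} is a finite surjective morphism $f:X\to Y$ of normal complex projective varieties. Its monodromy group $\Mon(f)$ is the Galois group of the Galois closure of $\C(X)|\C(Y)$, acting on the sheets. If $L$ is an ample divisor on $X$, then $f$ is an \emph{$L$-cover} if $L$ is numerically equivalent to the pull-back of a $\Q$-Cartier $\Q$-divisor. A \emph{layer} of $f$ is an indecomposable cover $X_1\to Y_1$ of degree at least two which appears in a factorization $X\to X_1\to Y_1\to Y$ of $f$. A finite simple group is \emph{exotic} if it is neither cyclic nor alternating.
\end{defn}

The monodromy group of a layer is primitive, so its socle is a power of a simple group. We call this simple group the \emph{type} of the layer.

\begin{thm}
\label{main}
Let $X$ be a smooth complex projective variety and let $L$ be an ample divisor on it. There is a constant $J=J(X,L)$ such that the following hold for every $L$-cover $f:X\to Y$.
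\begin{enumerate}[(i)]
\item If the type of a layer of $f$ is exotic, then its order is at most $J$. In particular, only finitely many exotic groups are monodromy groups of $L$-covers.
\item If $\pi_1(X)$ is finite, or if $X$ is a curve, then every exotic composition factor of $\Mon(f)$ has order at most $J$.
\end{enumerate}
\end{thm}

If $X$ has Picard number one, then every cover $X\to Y$ is an $L$-cover. Thus (ii) applies to all finite morphisms from a given smooth complete intersection of dimension at least three.

\begin{thm}
\label{endo}
For every $n$ there is a constant $J(n)$ such that the following hold for every surjective endomorphism $f$ of a normal complex projective variety of dimension $n$.
\begin{enumerate}[(i)]
\item If the type of a layer of $f$ is exotic, then its order is at most $J(n)$.
\item If $\deg f$ exceeds the dynamical degree $\lambda_{n-1}(f)$, for example if $f$ is polarized, then every exotic composition factor of $\Mon(f)$ has order at most $J(n)$.
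\end{enumerate}
\end{thm}

\begin{rem}
\label{sharp}
In both theorems (ii) fails without its extra hypothesis. Let $X\to C$ be the universal Abelian surface over a compact Shimura curve with a fine level structure, and let $f$ be multiplication by a large prime $p$. As $f$ is an endomorphism, it is an $L$-cover for every $L$. Its Galois closure contains the field of definition of the $p$-torsion sections, so $\Mon(f)$ maps onto $\mathrm{SL}_2(\mathbb{F}_p)$. The same construction on a rational elliptic surface with non-constant $j$-invariant shows that Theorem \ref{main}(ii) fails for dominant rational maps, already from $\PP^2$. We do not know whether the polarization can be omitted from Theorem \ref{main}.
\end{rem}

Let us describe the background. A finite subgroup of $\Bir(X)$ is the same as a subfield over which $\C(X)$ is a finite Galois extension. After questions of J.-P. Serre and V. L. Popov (\cite{Se09}, \cite{Po11}), Yu. Prokhorov and C. Shramov proved that these groups have solvable subgroups of bounded index, and Abelian ones when $X$ is rationally connected (\cite{PS14}, \cite{PS16}, together with C. Birkar's theorem \cite{Bi21}). A. Guld replaced `solvable' by `nilpotent' (\cite{Gu19}). In particular, the Galois subfields give rise to only finitely many non-Abelian composition factors. We ask what remains of this when the extension is not Galois. Alternating groups then have to be allowed, because of general projections.

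For curves this is the conjecture of R. Guralnick and J. Thompson (\cite{GT90}): in each genus only finitely many exotic groups are composition factors of monodromy groups. Its proof involved many authors, among them M. Liebeck, J. Saxl and A. Shalev (\cite{LS91}, \cite{LS99}), and was completed by D. Frohardt and K. Magaard (\cite{FM01}). We are not aware of a higher dimensional version in the literature. One cannot obtain it by restricting to a general curve in $Y$, since the genus of the preimage is usually comparable to the degree of the cover.

Here is the idea of the proof. As in the case of curves, we separate the inertia elements which fix a definite proportion of the sheets from those which fix almost none. A bounded number of elements of the first kind cannot generate a large exotic group (Theorem \ref{groupmain}). We record the two kinds in a weighted branch divisor $B$. The geometric core of the article is Theorem \ref{key}: a cover with a large exotic factor is induced from a variety $T$ on which $K_T+B$ is big. To prove it, we use the Minimal Model Program to reach either a Calabi--Yau variety or a bounded Fano pair. In the Fano case, a branch component of the first kind makes the remaining orbifold strictly negative, and this produces a fibration along which the cover is trivial. Finally, a Riemann--Hurwitz inequality shows that the map $X\dashrightarrow T$ has bounded degree with respect to $L$, which is incompatible with large monodromy.

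We use the classification of finite simple groups, but not the theorem of Frohardt and Magaard. Two of the quoted results come from recent preprints: the existence of good minimal models (\cite{OAI26}, see also \cite{CP26}), which enters only through Theorem \ref{MMP}, and the RCD property of singular Ricci-flat metrics (\cite{GSS26}), which enters only in Lemma \ref{CY}.

Section \ref{P} contains some elementary lemmas and the results we quote from birational geometry. In Section \ref{FGV} we prove Theorem \ref{key}. Section \ref{gp} contains the estimates for permutation groups. Theorems \ref{main} and \ref{endo} are proved in Section \ref{PMT}.

\section{Preliminaries}
\label{P}

All varieties are complex and irreducible. A \emph{fibration} is a dominant rational map with irreducible general fibre.

\subsection{Finite groups}

For a non-Abelian finite simple group $S$, let $d(S)$ be the least degree of a non-trivial complex representation. By Jordan's theorem, $d(S)\to\infty$ as $|S|\to\infty$. Every proper subgroup of $S$ has index greater than $d(S)$. Consequently, if $S\leq G$, then every subgroup of $G$ of index at most $d(S)$ contains $S$.

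\begin{defn}
A finite group $G$ is an \emph{$S$-group} if it has a normal subgroup $M\cong S^t$, $t\geq1$, with trivial centralizer. The $t$ simple direct factors of $M$ are the \emph{components} of $G$.
\end{defn}

\begin{lem}
\label{normal}
A non-trivial normal subgroup $N$ of an $S$-group $G$ is an $S$-group, and its components are components of $G$.
\end{lem}
\begin{proof}
Since $N$ does not centralize $M$, the group $M_1=N\cap M$ is a non-trivial product of components. Write $M=M_1\times M_2$. Then $M_2$ is normal in $G$ and meets $N$ trivially, so $N$ centralizes it. Hence $C_N(M_1)\leq C_G(M)=1$.
\end{proof}

\begin{lem}[cf. \cite{GT90}]
\label{layers}
Every composition factor of $\Mon(f)$ is a composition factor of the monodromy group of a layer of $f$.
\end{lem}
\begin{proof}
For a factorization $X\to X_1\to Y$, the kernel of $\Mon(f)\to\Mon(X_1\to Y)$ is a subdirect product of copies of a normal subgroup of $\Mon(X\to X_1)$. Now use induction on the degree.
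\end{proof}

\subsection{Minimal models, boundedness and positivity}

\begin{thm}[{\cite[Corollary 1.3.3]{BCHM10}, \cite[Theorem 11.1]{OAI26}}]
\label{MMP}
Let $(Y,B)$ be a $\Q$-factorial projective klt pair with rational coefficients such that $K_Y+B$ is not big. A suitable $(K_Y+B)$-MMP ends with a pair $(Y',B')$ and a morphism $Y'\to W$ with connected fibres, $\dim W<\dim Y$. If $K_Y+B$ is not pseudo-effective, this is a Mori fibre space. Otherwise $K_{Y'}+B'$ is $\Q$-linearly trivial over $W$.
\end{thm}

\begin{thm}
\label{bdd}
Let $n\geq1$ and let $I\subset[0,1]$ satisfy the descending chain condition. All varieties below are projective of dimension at most $n$.
\begin{enumerate}[(a)]
\item For every $\theta>0$, the $\theta$-lc Fano varieties form a bounded family.
\item There is a rational $\theta\in(0,1/2)$ with the following property. Let $F$ be $\Q$-factorial and klt of Picard number one, and let $\Theta$ have coefficients in $I$. If $(F,(1-2\theta)\Theta)$ is lc and $-(K_F+(1-2\theta)\Theta)$ is nef, then $(F,\Theta)$ is lc and $-(K_F+\Theta)$ is nef.
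\item There is an integer $m$ such that $|\lfloor m(K_T+B)\rfloor|$ is birational whenever $(T,B)$ is lc, $K_T+B$ is big and $B$ has coefficients in $I$.
\end{enumerate}
\end{thm}

Part (a) is \cite[Theorem 1.1]{Bi21} and part (c) is \cite[Theorem 1.3]{HMX14}. Part (b) says that neither the log canonical threshold of $\Theta$, nor a number $t$ with $(F,t\Theta)$ lc and $K_F+t\Theta\equiv0$, can approach $1$ from below. This follows from \cite[Theorems 1.1 and 1.5]{HMX14}.

\begin{thm}[{\cite[Theorem 3.4]{CP19}}]
\label{wp}
Let $(V,\Theta)$ be a projective log smooth pair with rational coefficients in $[0,1]$. Let $V\to T$ be a surjective morphism with connected fibres, $\mathcal F$ the foliation it defines, and $\Theta^{h}$ the horizontal part of $\Theta$. If $K_V+\Theta$ is pseudo-effective on the general fibre, then $K_{\mathcal F}+\Theta^{h}$ is pseudo-effective.
\end{thm}

(In \cite{CP19} this is stated on a suitable birational model of the morphism. The form above follows by pushing forward.)

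Let $X$ be normal and projective, let $T$ be smooth and projective, and let $\psi:X\dashrightarrow T$ be dominant. We say that $\psi$ is \emph{prepared} if every prime divisor $P\subset X$ dominates either $T$ or a prime divisor $D\subset T$. In the second case $P$ is \emph{vertical}, and $m_P$ denotes its multiplicity in $\psi^*D$. Every dominant map becomes prepared on all sufficiently high models of $T$. If $\psi$ is prepared and $\omega$ is a rational top form on $T$ with divisor $K_T$, then a local computation gives
\begin{equation}
\label{form}
\divi(\psi^*\omega)=\psi^*K_T+\sum_{P\text{ vertical}}(m_P-1)P.
\end{equation}

\section{Finite group actions on varieties}
\label{FGV}

\subsection{Rationally connected and Calabi--Yau varieties}

\begin{thm}[{\cite[Theorem 1.8]{PS16}, \cite{Bi21}}]
\label{RC}
The order of a non-Abelian finite simple group of birational automorphisms of a rationally connected variety is bounded in terms of the dimension.
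\end{thm}

Lower Ricci bounds on singular Calabi--Yau varieties have been applied to their fundamental groups in \cite{FGSW26}. We need only the doubling property.

\begin{lem}
\label{CY}
Let $Z$ be a projective klt variety of dimension at most $n$ with $K_Z\equiv0$. The order of a non-Abelian finite simple group $S$ of automorphisms of $Z$ is bounded in terms of $n$.
\end{lem}
\begin{proof}
An $S$-invariant ample class contains a unique singular Ricci-flat metric (\cite{EGZ09}), which is therefore $S$-invariant. By \cite[Theorem 1.1]{GSS26}, the metric completion of $Z_{\rm reg}$ is an $\mathrm{RCD}(0,2\dim Z)$ space. By the Bishop--Gromov inequality, each of its closed balls of radius $\rho$ is covered by $c=c(n)$ sets of diameter at most $\rho/4$.

Take $z\in Z_{\rm reg}$ not fixed by $S$, and let $\rho$ be the largest distance from $z$ to a point of its orbit. Let $A\subset S$ consist of the elements moving $z$ by at most $\rho/4$. Then $|A|\geq|S|/c$ and $A^3\neq S$. On the other hand, $A^3=S$ as soon as $|A|>|S|/d(S)^{1/3}$ (Gowers' trick, \cite[Corollary 1]{NP11}). Hence $d(S)\leq c^3$.
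\end{proof}

\subsection{Orbifold fundamental groups}

Let $V$ be normal and projective, and let $D=\sum D_j$ be a reduced divisor. Attach to each $D_j$ an index $r_j\in\{1,2,\dots,\infty\}$ and put $\Delta=\sum(1-1/r_j)D_j$. The group $\pi_1(V,\Delta)$ is the quotient of $\pi_1(V_{\rm reg}\setminus D)$ by the normal closure of the elements $\gamma_j^{r_j}$ with $r_j<\infty$, where $\gamma_j$ is a meridian of $D_j$. By the \emph{image} of a subvariety of $V_{\rm reg}\setminus D$ we mean the image of the fundamental group of its normalization. We use two known results.
\begin{itemize}
\item If $(V,\Delta)$ is klt and $-(K_V+\Delta)$ is ample, then $\pi_1(V,\Delta)$ is finite (\cite[Theorem 2]{Br21}).
\item For every normal variety $U$ and every quotient $\Pi$ of $\pi_1(U)$ there is a fibration of $U$, the Shafarevich map, which contracts a subvariety through a very general point exactly when its image in $\Pi$ is finite (\cite[Chapter 3]{Ko95}).
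\end{itemize}

\begin{prop}
\label{orbifold}
Suppose that $(V,D)$ is log smooth and $K_V+\Delta$ is not pseudo-effective. Then $V\setminus D$ has a fibration whose general fibre has positive dimension and finite image in $\pi_1(V,\Delta)$.
\end{prop}
\begin{proof}
Because of the Shafarevich map, it is enough to find, through a very general point, a subvariety of positive dimension with finite image. We use induction on $\dim V$. By \cite{BCHM10}, a $(K_V+\Delta)$-MMP ends with a $\Q$-factorial dlt pair $(F,\Delta_F)$ and a Mori fibre space $F\to W$. If $\dim W>0$, resolve the map $V\dashrightarrow F$ and give the new exceptional divisors index $\infty$. The general fibre over $W$ then satisfies the hypothesis, and its orbifold fundamental group maps to $\pi_1(V,\Delta)$. So induction applies.

We may thus assume that $F$ has Picard number one and $-(K_F+\Delta_F)$ is ample. As $V\dashrightarrow F$ extracts no divisor, $\pi_1(V,\Delta)$ is a quotient of $\Pi=\pi_1(F,\Delta_F)$, and we can work with $\Pi$. If $F$ is a curve, then $\Pi$ is finite. Let $\dim F\geq2$, and let $E_1,\dots,E_k$ be the components of index $\infty$, with meridians $\gamma_1,\dots,\gamma_k$. The quotient of $\Pi$ by the normal closure of these meridians is finite, by \cite{Br21} applied to $(F,\Delta_F-\sum E_j)$. So we may assume $k\geq1$.

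We claim that each $\gamma_j$ is central; the argument is in the style of \cite{No83}. By the Lefschetz theorem we may, for this purpose, cut $F$ down to a surface by general hyperplanes. Then $E_j$ is a smooth ample curve. Where $E_j$ meets another $E_i$, the pair is log smooth. At any other point of $E_j$ the pair is plt, so $F$ is locally $\C^2/\mu_a$ and $E_j$ is the image of an axis (\cite[Theorem 4.15]{KM98}). The non-zero coefficients of $\Delta_F$ are at least $1/2$. Hence, by adjunction, at most one further branch passes through the origin of $\C^2$, and it is smooth and transversal to that axis. It can be taken as the other axis. In all cases the local fundamental group of the complement of $\Supp\Delta_F$ is Abelian. Let $U$ be a small regular neighbourhood of $E_j$. Then $U\setminus\Supp\Delta_F$ is obtained by attaching these local pieces to an oriented punctured disc bundle, so $\gamma_j$ is central in its fundamental group by van Kampen's theorem. This group maps onto $\Pi$, because $U$ contains general members of a very ample system $|bE_j|$. The claim follows.

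So the centre of $\Pi$ has finite index, and $[\Pi,\Pi]$ is finite by Schur's theorem. The $\gamma_j$ span $H_1(\Pi,\Q)$, and a general complete intersection curve gives a non-trivial relation among them. Choose rational functions $u_2,\dots,u_k$ with $\divi u_j=a_jE_j-b_jE_1$, where $a_j,b_j>0$. They define a map $u:F\setminus\bigcup E_j\to(\C^*)^{k-1}$ and a homomorphism $u_*:\Pi\to\mathbb Z^{k-1}$ of rank $k-1$. The kernel of $u_*$ is therefore finite, so the components of the fibres of $u$ have finite image. These fibres have positive dimension. Otherwise some exterior product of the forms $du_j/u_j$ would be a non-zero section of $K_F+\sum E_j$, which is anti-ample.
\end{proof}

\subsection{Weighted branch divisors}

Fix $n$, and let $\theta=\theta(n)$ be given by Theorem \ref{bdd}(b) for the set
\[
I=\Bigl\{1-\frac1r,\ 1-\frac{99}{100r}\ :\ r\geq1\Bigr\}.
\]

\begin{defn}
A \emph{marking} of a finite group $G$ is a subset $\Sigma\ni1$ which is closed under conjugation and under taking powers. A marking of an $S$-group is \emph{$k$-thin} if no subgroup generated by $k$ elements of $\Sigma$ contains a component.
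\end{defn}

Given a marking, put $v(1)=1$, $v(g)=99/100$ for $g\in\Sigma\setminus\{1\}$, and $v(g)=0$ for $g\notin\Sigma$. Define
\[
w(g)=\max_{j\geq1}\frac{v(g^j)}{j},\qquad \beta(g)=(1-\theta)(1-w(g)).
\]
These numbers depend only on the conjugacy class of $\langle g\rangle$. Let $r=r(g)$ be the least positive integer with $g^r\in\Sigma$. It divides the order of $g$. So $w(g)=1/r$ if $g^r=1$, and $w(g)=99/(100r)$ otherwise. In particular $1-w(g)\in I$, and $1/200\leq\beta(g)\leq1-\theta$ for $g\neq1$. Clearly $w(g^a)\leq a\,w(g)$ for $a\geq1$, whence
\begin{equation}
\label{mono}
1-\beta(g^a)\leq a\,(1-\beta(g)).
\end{equation}

A \emph{$G$-variety} is a variety $Z$ with a faithful birational action of $G$. For a normal model $Y$ of $Z/G$ and a prime divisor $E\subset Y$, let $g_E$ generate an inertia group over $E$. The \emph{weighted branch divisor} is
\[
B_Y=\sum_E\beta(g_E)E.
\]
A \emph{quotient} of $Z$ is a $G$-variety $Z'$ with an equivariant fibration $Z\dashrightarrow Z'$. Note that the action on $Z'$ is required to be faithful. A quotient induces a fibration $\varphi:Y\dashrightarrow T$ onto a model $T$ of $Z'/G$, and $Z$ is birational to the pull-back of $Z'$. If $E$ dominates $T$, then $g_E=1$. If $E$ has multiplicity $m_E$ over a prime divisor $D\subset T$, then $\langle g_E\rangle$ is conjugate to $\langle g_D^{m_E}\rangle$.

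We say that $Z$ is \emph{of weighted general type} if $\dim Z>0$ and $K_Y+B_Y$ is big on every projective model for which $(Y,B_Y)$ is log smooth. Borrowing F. Campana's term (\cite{Ca04}), we call $Z$ \emph{special} if none of its quotients, including $Z$ itself, is of weighted general type. Quotients of a special $G$-variety are special. The next lemma is a variant of Campana's theorem that varieties of Kodaira dimension zero are special.

\begin{lem}
\label{special}
Suppose that $Z/G$ has a projective model $F$ such that $(F,B_F)$ is klt and $-(K_F+B_F)$ is ample or numerically trivial. Then $Z$ is special.
\end{lem}
\begin{proof}
Choose $\Theta\geq B_F$ with $(F,\Theta)$ klt and $K_F+\Theta\equiv0$. Consider a quotient of $Z$, and choose the model $T$ so that $(T,B_T)$ is log smooth and $\varphi:F\dashrightarrow T$ is prepared. Let $\mathcal F$ be the foliation of $\varphi$, and split $\Theta=\Theta^h+\Theta^v$ into horizontal and vertical parts. We apply Theorem \ref{wp} on a log resolution, with boundary the strict transform of $\Theta$ plus the reduced exceptional divisor, and push forward. Thus $K_{\mathcal F}+\Theta^h$ has non-negative degree with respect to an ample divisor on $F$. So $K_F-K_{\mathcal F}+\Theta^v$ has non-positive degree.

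The class $K_F-K_{\mathcal F}$ is that of the divisor \eqref{form}. For $E$ over $D$, \eqref{mono} gives $m_E-1+\beta(g_E)\geq m_E\beta(g_D)$. Therefore $\varphi^*(K_T+B_T)$ has non-positive degree. If $\dim T>0$, it follows that $K_T+B_T$ is not big.
\end{proof}

\subsection{Quotients of weighted general type}

\begin{thm}
\label{key}
There is a constant $k=k(n)$ with the following property. Let $G$ be an $S$-group with $|S|>k$, equipped with a $k$-thin marking. Then every $G$-variety of dimension at most $n$ has a quotient of weighted general type.
\end{thm}
\begin{proof}
Assume the contrary. Then there are $S_i$-groups $G_i$ with $k_i$-thin markings $\Sigma_i$, and special $G_i$-varieties $Z_i$ of a fixed dimension $d\leq n$, where $|S_i|\to\infty$ and $k_i\to\infty$. Choose such a sequence with $d$ minimal. Clearly $d>0$. We freely pass to subsequences. By minimality we may assume that
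\begin{equation}
\label{noq}
\text{no $Z_i$ has a quotient of dimension less than $d$.}
\end{equation}

\emph{Step 1: reduction to Picard number one.} Suppose that a klt model $(Y,B_Y)$ of $Z_i/G_i$ has a morphism $Y\to W$ with connected fibres, $0<\dim W<d$, such that $-(K_Y+B_Y)$ is ample or numerically trivial on the general fibre $F$. Let $N$ be the kernel of the action of $G_i$ on the Stein factorization of $Z_i\dashrightarrow W$. By \eqref{noq}, $N\neq1$. By Lemma \ref{normal}, $N$ is an $S_i$-group, and the marking $\Sigma_i\cap N$ is $k_i$-thin. A component of the preimage of $F$ is an $N$-variety with weighted branch divisor $B_Y|_F$. It is special by Lemma \ref{special}. By the minimality of $d$, this situation occurs for only finitely many $i$, which we discard.

Since $Z_i$ is special, $K_Y+B_Y$ is not big on some log smooth model. This pair is $\theta$-lc, and so is the result of the MMP in Theorem \ref{MMP}. By the previous paragraph, the base $W$ is a point. So we reach either a log Fano pair of Picard number one, or a pair with $K_Y+B_Y\equiv0$. In the second case, suppose that $B_Y=0$. Then the normalization of $Y$ in $\C(Z_i)$ is \'etale over $Y$ in codimension one, so it is klt with numerically trivial canonical class. For large $i$ this contradicts Lemma \ref{CY}. Hence $B_Y\neq0$, and a $K_Y$-MMP leads to a Mori fibre space. Its steps are crepant for $K_Y+B_Y$, and its base is again a point.

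In all cases we obtain a $\Q$-factorial Fano model $F_i$ of Picard number one, with weighted branch divisor $B_i$, such that $(F_i,B_i)$ is $\theta$-lc and $-(K_{F_i}+B_i)$ is nef.

\emph{Step 2: boundedness.} By Theorem \ref{bdd}(a) there are very ample divisors $H_i$ on $F_i$ with $H_i^d$ and $-K_{F_i}\cdot H_i^{d-1}$ bounded. The non-zero coefficients of $B_i$ are at least $1/200$, so $\Supp B_i$ has bounded degree. We may therefore assume that there are
\begin{itemize}
\item a smooth projective family $\mathcal V\to U$ over a variety $U$,
\item a relative simple normal crossing divisor $\mathcal D=\sum\mathcal D^j$, each $\mathcal D^j$ having irreducible fibres,
\item points $s_i\in U$, every subsequence of which is Zariski dense,
\end{itemize}
such that the fibre $V_i$ over $s_i$ is a log resolution of $(F_i,B_i)$, and the fibre $D_i$ of $\mathcal D$ consists of the exceptional divisor and the strict transform of $\Supp B_i$. We may assume that the set of those $j$ for which $D_i^j$ is exceptional does not depend on $i$. For these $j$ put $r_j=\infty$. For the others let $g_{ij}$ be the inertia generator. We may assume that $r(g_{ij})$ is either a constant $r_j$ or tends to $r_j=\infty$. After passing to a further subsequence, either Step 3 or Step 4 applies.

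\emph{Step 3: assume that $g_{ij}^{r_j}=1$ whenever $r_j<\infty$.} Let $\Theta_i=\sum_E(1-1/|g_E|)E$ be the ordinary branch divisor on $F_i$. Its coefficients lie in $I$, and $(1-2\theta)\Theta_i\leq B_i$ for large $i$. By the choice of $\theta$, the divisor $-(K_{F_i}+\Theta_i)$ is nef. Replace $Z_i$ by the normalization of $F_i$ in $\C(Z_i)$. Then $-K_{Z_i}$ is $\Q$-Cartier and nef.

If $Z_i$ is not uniruled, the canonical class of a resolution is pseudo-effective (\cite{BDPP13}). Then $K_{Z_i}\equiv0$ and $Z_i$ has canonical singularities, which contradicts Lemma \ref{CY} for large $i$. If $Z_i$ is uniruled, consider its MRC fibration. By \eqref{noq}, the kernel of the action of $G_i$ on the base is non-trivial. It contains a copy of $S_i$, which acts faithfully on a general fibre. For large $i$ this contradicts Theorem \ref{RC}.

\emph{Step 4: assume that for some $j_0$ we have $r_{j_0}<\infty$ and $g_{ij_0}^{r_{j_0}}\neq1$ for all $i$.} Put $\Theta_i=B_i/(1-\theta)$. By the choice of $\theta$, the divisor $-(K_{F_i}+\Theta_i)$ is nef. Let $\Delta=\sum(1-1/r_j)\mathcal D^j$, and let $\Delta_i$ be the push-forward of $\Delta|_{V_i}$ to $F_i$. The coefficient of $\Delta_i-\Theta_i$ is $-1/(100r_{j_0})$ along the component $j_0$. It is non-positive along the other components of finite index, and it tends to zero along those of infinite index. As the degrees of the components are bounded,
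\[
(K_{F_i}+\Delta_i)\cdot H_i^{d-1}<0
\]
for large $i$. Hence $K_{V_i}+\Delta|_{V_i}$ is not pseudo-effective. Pseudo-effectivity specializes, so the same is true on a very general fibre $(V,D)$ of the family.

Apply Proposition \ref{orbifold} to this fibre. Let $\Gamma=\pi_1(V\setminus D)$, and let $\Lambda\leq\Gamma$ be the image of the general fibre of the resulting fibration. It is a finitely generated normal subgroup. The kernel $\Lambda_0$ of $\Lambda\to\pi_1(V,\Delta|_V)$ has finite index in $\Lambda$, so it is finitely generated too. Thus $\Lambda_0$ lies in a subgroup generated by finitely many, say $k_0$, conjugates of the elements $\gamma_j^{r_j}$ with $r_j<\infty$.

Since the fibre is very general, the fibration spreads out over a variety $U'$ dominating $U$. After shrinking $U'$, the family together with its divisor and its fibration is topologically locally trivial (\cite{Ve76}). The image of $U'$ contains $s_i$ for large $i$. So we can identify $\pi_1(V_i\setminus D_i)$ with $\Gamma$, respecting meridians, in such a way that $\Lambda$ is the image of the general fibre of a fibration $V_i\dashrightarrow T_i$ with $\dim T_i<d$.

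Let $\rho_i:\Gamma\to G_i$ be the surjection defined by $Z_i$. If $\rho_i(\Lambda)=1$, then $\rho_i$ comes from an open subset of $T_i$, against \eqref{noq}. So the normal subgroup $\rho_i(\Lambda)$ contains a component of $G_i$. When $d(S_i)\geq|\Lambda:\Lambda_0|$, this component lies in $\rho_i(\Lambda_0)$. But $\rho_i(\Lambda_0)$ is contained in a subgroup generated by $k_0$ elements of $\Sigma_i$. This is impossible once $k_i\geq k_0$.
\end{proof}

\section{Calculations in primitive permutation groups}
\label{gp}

For a permutation $g$ of a finite set $\Omega$, write $\fpr(g)=|\Fix(g)|/|\Omega|$, and let $\orb(g)$ be the number of cycles of $g$ divided by $|\Omega|$. The following theorem serves the same purpose as the fixed point ratio estimates of \cite{LS91}, \cite{LS99} and \cite{FM01}.

\begin{thm}
\label{groupmain}
Let $G$ be a finite primitive permutation group with a composition factor $S$ of Lie type. There is a quotient $G\to\overline G$, $g\mapsto\overline g$, which is an $S$-group, which equals $G$ if the socle of $G$ is a power of $S$, and which has the following properties.
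\begin{enumerate}[(a)]
\item If $\overline g\neq1$, then $\fpr(g)\leq49/50$.
\item Let $\varepsilon>0$ and $k\geq1$. If $|S|$ exceeds a constant depending only on $\varepsilon$ and $k$, and $\fpr(g_1),\dots,\fpr(g_k)\geq\varepsilon$, then $\langle\overline g_1,\dots,\overline g_k\rangle$ contains no component of $\overline G$.
\end{enumerate}
\end{thm}

We use three facts about a simple group $S$ of Lie type. Here $\chi$ is a non-trivial irreducible character, $1\neq x\in S$, and $c_0,c_1>0$ are absolute constants.
\begin{itemize}
\item $|\chi(x)|\leq\frac{19}{20}\chi(1)$ (\cite{Gl95}).
\item $|\chi(x)|\leq\chi(1)^{1-c_0\log|x^S|/\log|S|}$ (\cite[Theorem A]{LT24}).
\item $S$ has at most $d(S)^{c_1}$ conjugacy classes. This follows from the upper bound for the class number in \cite{FG12} and the lower bound for $d(S)$ in \cite{LS74}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{groupmain}]
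Let $M$ be the socle of $G$. If $M$ is a power of $S$, put $\overline G=G$. Otherwise let $\overline G$ be the group of automorphisms which $G$ induces on a chief factor that is a power of $S$. In both cases $\overline G$ is an $S$-group. By Lemma \ref{normal}, a normal subgroup of $G$ without composition factor $S$ has trivial image in $\overline G$.

Suppose first that $M$ is Abelian. Then $G$ is a group of affine transformations of $M$, and $\overline G$ is a quotient of its linear part. Since $\fpr(g)\leq1/|M:C_M(g)|$, we get (a). In (b), the subgroup $M_0=\bigcap C_M(g_i)$ has index at most $\varepsilon^{-k}$, and $M_1=\sum[M,g_i]$ has order at most $\varepsilon^{-k}$. The linear part $x$ of any element of $\langle g_1,\dots,g_k\rangle$ satisfies $x-1\in\Hom(M/M_0,M_1)$. So $\langle\overline g_1,\dots,\overline g_k\rangle$ has bounded order, which proves (b).

From now on $M=T_1\times\dots\times T_s$ with isomorphic non-Abelian simple groups $T_i$. It is transitive and has trivial centralizer. For an irreducible character $\chi=\chi_1\otimes\dots\otimes\chi_s$ of $M$, let $\mu(\chi)$ be the dimension of the $\chi$-isotypic part of $\C^\Omega$, divided by $|\Omega|$. This is a probability measure. A product of $b$ of the $T_i$ is normal in $M$, so its orbits have a common size $\ell$. It acts faithfully on each orbit, as no $T_i$ has a fixed point. Hence $\ell!\geq60^b$, $\ell\geq5$ and $\ell>d(T_1)$. The $\mu$-probability that $\chi$ is trivial on this product is $1/\ell$.

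Only the $g$-stable isotypic parts contribute to the trace of $g\in G$ on $\C^\Omega$. Such a part has the form $U_1\otimes\dots\otimes U_s\otimes W$, where $U_i$ affords $\chi_i$. By Schur's lemma, $g$ acts on it by permuting the $U_i$, followed by a tensor product of unitary maps. A cycle of length $e$ through $i$ contributes a factor of absolute value at most $\chi_i(1)^{1-e}$ to the normalized trace. We draw two conclusions. If $g$ moves some $T_i$, then
\begin{equation}
\label{move}
\fpr(g)\leq\min\Bigl\{\frac15+\frac45\cdot\frac12,\ \frac{2}{d(T_1)}\Bigr\}.
\end{equation}
If $g$ moves at least $ab$ of the $T_i$, choose $a$ disjoint sets of $b$ moved factors. Outside a set of measure at most $a/\ell_b$, where $\ell_b$ is the least $\ell$ with $\ell!\geq60^b$, the character $\chi$ is non-trivial on some factor in each set. So $\fpr(g)\leq a/\ell_b+2^{-a/2}$. Consequently, if $\fpr(g)\geq\varepsilon$, then the number of factors moved by $g$ is bounded in terms of $\varepsilon$.

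Suppose that $T_1\not\cong S$. As outer automorphism groups of simple groups are solvable, $\overline G$ is a quotient of the group which $G$ induces on $\{T_1,\dots,T_s\}$. Then (a) follows from \eqref{move}. In (b), the $g_i$ together move boundedly many factors, so $\langle\overline g_1,\dots,\overline g_k\rangle$ has bounded order.

Finally let $T_1\cong S$. For $1\neq x\in M$ the first character bound gives
\[
\fpr(x)\leq\frac15+\frac45\cdot\frac{19}{20}=\frac{24}{25}.
\]
For $g\in G$ and $h\in M$ put $x(h)=g^{-1}hgh^{-1}\in M$. This element fixes $\Fix(g)\cap h\Fix(g)$. If $g\neq1$, then $x(h)\neq1$ for some $h$. So $2\fpr(g)-1\leq24/25$, which is (a).

For (b), let $\fpr(g)\geq\varepsilon$ and let $|S|$ be large. By \eqref{move}, $g$ normalizes every $T_i$. Since $M$ is transitive, the average of $|\Fix(g)\cap h\Fix(g)|/|\Omega|$ over $h\in M$ is $\fpr(g)^2$. Hence $\fpr(x(h))\geq\varepsilon^2/2$ for a proportion at least $\varepsilon^2/2$ of all $h$. Take such an $h$, and let $h_1$ and $x_1=g^{-1}h_1gh_1^{-1}$ be the coordinates of $h$ and $x(h)$ in $T_1$. The probability that $\chi_1$ is trivial is less than $1/d(S)\leq\varepsilon^2/4$. So some non-trivial $\chi_1$ satisfies $|\chi_1(x_1)|\geq(\varepsilon^2/4)\chi_1(1)$. By the second character bound,
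\[
|x_1^{T_1}|\leq|S|^\eta,\qquad\text{where }\eta=\frac{\log(4/\varepsilon^2)}{c_0\log d(S)}.
\]
At most $|S|^{(1+c_1)\eta}$ elements of $T_1$ satisfy this inequality. Indeed, if a non-trivial element does, then $d(S)\leq|S|^\eta$, and there are at most $|S|^{c_1\eta}$ classes. The fibres of $h_1\mapsto x_1$ are cosets of $C_{T_1}(g)$, so
\[
|T_1:C_{T_1}(g)|\leq2\varepsilon^{-2}|S|^{(1+c_1)\eta}.
\]
Now $\eta\to0$ as $|S|\to\infty$. Thus for large $|S|$ the elements $g_1,\dots,g_k$ centralize a common non-trivial element of $T_1$, and the group they generate cannot contain $T_1$. The same applies to the other components.
\end{proof}

Next we compare cycle counts with the weights of Section \ref{FGV}.

\begin{lem}
\label{compare}
In the situation of Theorem \ref{groupmain}, suppose that $|S|$ is sufficiently large in terms of $n$. Then $\overline G$ has a $k(n)$-thin marking such that $\orb(g)\leq1-\beta(\overline g)$ for all $g\in G$.
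\end{lem}
\begin{proof}
Choose an integer $R$ and $\varepsilon\in(0,1)$ with $R\varepsilon+1/R\leq\theta/100$. Let $\Sigma$ be the union of those cyclic subgroups of $\overline G$ which are generated by at most $R$ elements $\overline h$ with $\fpr(h)\geq\varepsilon$. This is a marking. It is $k(n)$-thin by Theorem \ref{groupmain}(b), applied to $Rk(n)$ elements.

The number $\orb(g)$ is the average over $\Omega$ of $1/\ell$, where $\ell$ is the length of the cycle through a point. Let $Q$ be the set of those $j\leq R$ for which $\fpr(g^j)\geq\varepsilon$. The points with $\ell\notin Q$ contribute at most $R\varepsilon+1/R$. If $Q\neq\emptyset$, let $e=\gcd Q$, so that $\overline g^{\,e}\in\Sigma$. The points with $\ell\in Q$ have $\ell=e$ or $\ell\geq2e$. By Theorem \ref{groupmain}(a) they contribute at most
\[
\frac{1+\fpr(g^e)}{2e}\leq\frac{v(\overline g^{\,e})}{e}\leq w(\overline g).
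\]
Hence $\orb(g)\leq w(\overline g)+\theta/100$. If $\overline g\neq1$, this is at most $w(\overline g)+\theta(1-w(\overline g))=1-\beta(\overline g)$. If $\overline g=1$, there is nothing to prove.
\end{proof}

\section{Proof of the Main Theorems}
\label{PMT}

Let $X_1\to Y_1$ be an indecomposable cover of $n$-dimensional varieties, of degree $N$ and with monodromy group $G$. Suppose that $G$ has an exotic composition factor $S$ of order greater than a sufficiently large constant $J(n)$. By the classification, $S$ is of Lie type. Take $\overline G$ from Theorem \ref{groupmain} and mark it by Lemma \ref{compare}. The corresponding quotient of the Galois closure is a $\overline G$-variety $Z$, and $Y_1$ is a model of $Z/\overline G$.

By Theorem \ref{key}, $Z$ has a quotient $Z'$ of weighted general type. Choose a model $T$ of $Z'/\overline G$ such that $(T,B_T)$ is log smooth and $\varphi:Y_1\dashrightarrow T$ is prepared. The coefficients of $B_T$ lie in $(1-\theta)I$. By Theorem \ref{bdd}(c) there is $m=m(n)$ such that
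\[
M_T=\lfloor m(K_T+B_T)\rfloor
\]
defines a birational map. We keep this notation to the end of the article.

If $S$ is the type of the layer, then $\overline G=G$. In this case let $G_0\leq G$ be the subgroup corresponding to $X_1$, and put $T_1=Z'/G_0$. Then
\begin{equation}
\label{induced}
[\C(T_1):\C(T)]=N\qquad\text{and}\qquad\C(X_1)=\C(Y_1)\cdot\C(T_1).
\end{equation}

For a normal projective variety $X$, fix an ample divisor $A_X$ such that every sheaf of reflexive differentials $\Omega_X^{[j]}$ embeds into a direct sum of copies of $\mathcal O_X(A_X)$. For a divisor $P$ on $X$ write $\deg_LP=P\cdot L^{n-1}$.

\begin{prop}
\label{RH}
Let $h:X\to Y_1$ be an $L$-cover which factors through $X_1$, and let $\psi=\varphi\circ h$. Then
\[
0<\deg_L\psi^*(K_T+B_T)\leq\deg_LA_X.
\]
In particular, the pull-back to $X$ of a ratio of two sections of $M_T$ has polar divisor of degree at most $m\deg_LA_X$.
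\end{prop}
\begin{proof}
The first inequality holds because $K_T+B_T$ is big and $\dim T>0$. The map $\psi$ is prepared, and the divisor \eqref{form} has degree at most $\deg_LA_X$. So it is enough to show that the difference
\[
\psi^*(K_T+B_T)-\divi(\psi^*\omega)=\sum_{P\text{ vertical}}\bigl(1-m_P(1-\beta(g_{\psi(P)}))\bigr)P
\]
has non-positive degree. Fix a prime divisor $E\subset Y_1$ of multiplicity $m_E$ over $D\subset T$, and let $g\in G$ generate an inertia group over $E$. For the prime divisors $P\subset X$ over $E$, let $e_P$ be the ramification index and let $f_P$ be the degree of $P\to E$. Then $m_P=e_Pm_E$ and $\sum e_Pf_P=\deg h$. Since $L$ comes from $Y_1$, we have $\deg_LP=f_P\delta_E$ with $\delta_E>0$ independent of $P$. Thus the divisors over $E$ contribute
\[
\delta_E\Bigl(\sum f_P-m_E(1-\beta(g_D))\deg h\Bigr).
\]
Here $\sum f_P$ is the number of points over a general point of $E$, which is at most $\orb(g)\deg h$. By Lemma \ref{compare} and \eqref{mono},
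\[
\orb(g)\leq1-\beta(\overline g)\leq m_E(1-\beta(g_D)).
\]
So the contribution is non-positive.
\end{proof}

\begin{lem}
\label{Bezout}
Let $X$ be a normal projective variety of dimension $n$, let $L$ be very ample and let $c$ be a positive integer. Let $u_1,\dots,u_s$ be algebraically independent rational functions whose polar divisors have degree at most $c$. Then the algebraic closure of $\C(u_1,\dots,u_s)$ in $\C(X)$ has degree at most $c^nL^n$ over $\C(u_1,\dots,u_s)$.
\end{lem}
\begin{proof}
Taking cones over the components, we see that an effective divisor of degree at most $c$ is contained in a member of $|cL|$. So each $u_i$ is a ratio of two sections of $cL$. The degree in question is the number of components of a general fibre of $(u_1,\dots,u_s)$. Their closures are components of a linear section of $X$ in the embedding by $cL$. By B\'ezout's theorem there are at most $(cL)^n$ of them.
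\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $L$ is very ample. In this proof `bounded' means bounded in terms of $(X,L)$. By Lemma \ref{layers} it is enough to consider a layer $X_1\to Y_1$ of $f$ and an exotic composition factor $S$ of its monodromy group, with $|S|>J(n)$. We use the notation above. By Proposition \ref{RH} and Lemma \ref{Bezout}, the algebraic closure of $\C(T)$ in $\C(X)$ has bounded degree $\nu$ over $\C(T)$.

If $S$ is the type of the layer, then $N\leq\nu$ by \eqref{induced}, and $|S|\leq\nu!$. This proves the first assertion of (i). If $\Mon(f)$ is simple, then a maximal subgroup containing the stabilizer of a sheet defines a layer of type $\Mon(f)$, which gives the second assertion. If $X$ is a curve, then $\C(X)$ is algebraic over $\C(T)$, and again $N\leq\nu$.

It remains to treat the case when $\pi_1(X)$ is finite. The Jacobian of $\dim T+1$ general sections of $M_T$ is a non-zero section of $K_T+(\dim T+1)M_T$. Hence $\deg_L\psi^*K_T$ is bounded from below, and $\deg_L\psi^*B_T$ is bounded by Proposition \ref{RH}. As the non-zero coefficients of $B_T$ are at least $1/200$, we obtain
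\[
\deg_L\psi^*(\Supp B_T)\leq c
\]
with $c$ bounded. Let $D_X$ be the support of $\psi^*B_T$. The pull-back of $Z'$ to $X$ is unramified outside $D_X$, so it defines a homomorphism $\rho:\pi_1(X\setminus D_X)\to\overline G$. Its image has index at most $\nu$.

Let $P$ be a component of $D_X$, lying over $P_1\subset X_1$ and $E\subset Y_1$. Let $g\in G$ generate an inertia group over $E$, and let $e_1$ and $f_1$ be the ramification index and the degree of $P_1$ over $E$. Then $g$ has at least $f_1$ cycles of length $e_1$, and $e_1$ divides $e_P$. Therefore
\[
\fpr(g^{e_P})\geq\frac{e_1f_1}{N}\geq\frac{e_Pf_P}{\deg h}=\frac{e_P\deg_LP}{\deg_Lh^*E}\geq\frac1c.
\]
A meridian of $P$ is sent by $\rho$ to a conjugate of a power of $\overline g^{\,e_P}$. So every meridian is sent to the image of an element of $G$ with fixed point ratio at least $1/c$.

The meridians generate the kernel $\Gamma_0$ of $\pi_1(X\setminus D_X)\to\pi_1(X)$. This kernel has finite index, so it is finitely generated, and finitely many meridians suffice. The pairs $(X,D_X)$ with $\deg_LD_X\leq c$ have finitely many topological types (\cite{Ve76}). Hence $\Gamma_0$ is generated by a bounded number $k$ of meridians. The subgroup $\rho(\Gamma_0)$ has index at most $\nu|\pi_1(X)|$ in $\overline G$, so it contains the components of $\overline G$ if $|S|$ is large. Theorem \ref{groupmain}(b), with this $k$ and $\varepsilon=1/c$, now shows that $|S|$ is bounded.
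\end{proof}

\begin{proof}[Proof of Theorem \ref{endo}]
Let $f:X\to X$ be a surjective endomorphism and let $L$ be very ample. The map $f$ is finite, and $f^*$ is bijective on $N^1(X)_\Q$. Let $X_1\to Y_1$ be a layer of $f$ whose monodromy group has an exotic composition factor $S$ with $|S|>J(n)$. Let $h:X\to Y_1$ and $\psi$ be as above. Proposition \ref{RH} applies to $h\circ f^j$ for every $j\geq0$, with any ample divisor.

For (ii), use the divisor $(f^j)^*L$. We get
\[
0<(\deg f)^j\deg_L\psi^*(K_T+B_T)\leq A_X\cdot\bigl((f^j)^*L\bigr)^{n-1}.
\]
The $j$-th root of the right hand side tends to $\lambda_{n-1}(f)$. So $\deg f\leq\lambda_{n-1}(f)$. Together with Lemma \ref{layers}, this proves (ii).

For (i), use $L$ itself. Choose finitely many ratios of sections of $M_T$ which generate $\C(T)\subset\C(X)$, and let $\mathcal U$ be the set of their images under all the maps $(f^j)^*$. The polar divisors of the elements of $\mathcal U$ have bounded degree. Let $\mathcal K$ be the algebraic closure of $\C(\mathcal U)$ in $\C(X)$. Then $f^*\mathcal K\subset\mathcal K$ is a finite extension, say of degree $e$. Choose a transcendence basis $u_1,\dots,u_s\in\mathcal U$ of $\mathcal K$. The degree of $\mathcal K$ over $\C((f^j)^*u_1,\dots,(f^j)^*u_s)$ is at least $e^j$, and by Lemma \ref{Bezout} it is bounded independently of $j$. Hence $e=1$. If $S$ were the type of the layer, we would have
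\[
\C(T_1)\subset\mathcal K=f^*\mathcal K\subset f^*\C(X)\subset\C(Y_1).
\]
By \eqref{induced} this gives $\C(X_1)=\C(Y_1)$, a contradiction.
\end{proof}

\end{document}
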